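\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vr}{\operatorname{vr}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Sharp dimension-free stability of the Petty projection inequality for sets of finite perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The relative deficit in the Petty projection inequality for a set of finite perimeter is shown to control the square of its distance to ellipsoids, with a constant independent of the dimension. Both the exponent and the order of the constant are optimal. The analogous estimate for the affine Sobolev--Zhang inequality confirms a conjecture of Nguyen. We obtain these results by proving that the affine deficit is equivalent to the least Euclidean deficit of a linear image, and that the constant in the quantitative isoperimetric inequality grows linearly with the dimension.
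\end{abstract}

\section{Introduction}

One of the central affine isoperimetric inequalities of the Brunn--Minkowski theory is the Petty projection inequality \cite{Petty},
\begin{equation}\label{petty}
|E|^{n-1}|\Pi^*E|\le(\omega_n/\omega_{n-1})^n .
\end{equation}
Here $E\subset\R^n$ is a convex body, $\Pi^*E$ is its polar projection body, and $\omega_n$ is the volume of the unit ball. The inequality is stronger than the classical isoperimetric inequality, and its extremals are the ellipsoids. Zhang \cite{Zhang} extended it to compact domains with piecewise $C^1$ boundary and derived the affine Sobolev inequality. Wang \cite{Wang} extended both results, with their equality cases, to sets of finite perimeter and to $BV$ functions. Lin \cite{Lin} then proved \eqref{petty} for compact sets of finite perimeter directly by Steiner symmetrization.

Much less is known about sets that almost attain equality. For convex bodies, B\"or\"oczky \cite{Bor} showed that the deficit in \eqref{petty} controls the Banach--Mazur distance to the ball raised to the power $1680n$. Nguyen \cite{Nguyen} deduced a stability estimate on $BV(\R^n)$ with the same exponent, and conjectured that the right exponent there is $2$. Exponents of the same size appear in the recent work of Mar\'in Sola \cite{MS}. Sharp stability for the affine $L_p$ Sobolev inequality has been obtained for $1<p<n$ \cite{FLZ,FLY}, a range that excludes \eqref{petty}. For the Euclidean isoperimetric inequality the exponent $2$ is due to Fusco, Maggi and Pratelli \cite{FuMP}. Figalli, Maggi and Pratelli \cite{FiMP} obtained a constant polynomial in $n$, and Fusco and Julin \cite{FJ} added the oscillation of the normal to the remainder.

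In this paper we prove the stability of \eqref{petty} with the optimal exponent and the optimal dependence on the dimension. Throughout, $n\ge2$, and $c,C$ denote positive \emph{absolute} constants whose values may change from line to line.

Let $\mathcal F^n$ be the class of all sets $E\subset\R^n$ of finite perimeter with $0<|E|<\infty$. The affine asymmetry of $E\in\mathcal F^n$ is
\[
\alpha_a(E)=\inf\Big\{\frac{|E\triangle D|}{|E|}:\ D\text{ an ellipsoid},\ |D|=|E|\Big\}.
\]
The same infimum over balls is the Fraenkel asymmetry $\alpha(E)$.

\begin{theorem}\label{T1}
For every $n\ge2$ and every $E\in\mathcal F^n$,
\[
|E|^{n-1}|\Pi^*E|\le(\omega_n/\omega_{n-1})^n\big(1-c\,\alpha_a(E)^2\big).
\]
\end{theorem}

Put $n'=n/(n-1)$. Let $BV(\R^n)$ consist of the functions $f\in L^{n'}(\R^n)$ whose distributional gradient $Df=\nu^f|Df|$ is a finite measure. For $f\ne0$, the projection body $\Pi f$ has support function
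\[
h_{\Pi f}(z)=\frac12\int_{\R^n}|z\cdot\nu^f|\,d|Df|,
\]
and $\Pi^*f$ is its polar. The affine and Euclidean deficits are
\[
\delta_a(f)=\frac{\omega_n}{\omega_{n-1}|\Pi^*f|^{1/n}\|f\|_{n'}}-1,\qquad
\delta(f)=\frac{|Df|(\R^n)}{n\omega_n^{1/n}\|f\|_{n'}}-1 .
\]
When $f=\chi_E$ we write $\Pi^*E$, $\delta_a(E)$ and $\delta(E)$. Following \cite{Nguyen}, let $d_a(f)$ be the infimum of $\|f-g\|_{n'}^{n'}/\|f\|_{n'}^{n'}$ over all multiples $g$ of characteristic functions of ellipsoids with $\|g\|_{n'}=\|f\|_{n'}$. The next theorem proves Nguyen's conjecture.

\begin{theorem}\label{T2}
For every nonzero $f\in BV(\R^n)$ we have $d_a(f)^2\le Cn\,\delta_a(f)$.
\end{theorem}

These estimates follow from two further theorems. The first transfers Euclidean stability results to the affine setting at the cost of an absolute factor.

\begin{theorem}\label{T3}
For every nonzero $f\in BV(\R^n)$ there is $A\in SL(n)$ such that
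\[
c\,\delta(f\circ A)\le\delta_a(f)\le\delta(f\circ A).
\]
\end{theorem}

The second gives the order of the constant in the inequalities of \cite{FuMP,FJ}. For $E\in\mathcal F^n$ with $|E|=\omega_n$, reduced boundary $\partial^*E$ and outer normal $\nu$, set
\begin{equation}\label{Theta}
\Theta(E)=\inf_{x_0\in\R^n}\Big\{\frac{|E\triangle(x_0+B^n)|^2}{\omega_n^2}
+\frac1{2n\omega_n}\int_{\partial^*E}\Big|\nu-\frac{x-x_0}{|x-x_0|}\Big|^2d\mathcal H^{n-1}\Big\}.
\end{equation}

\begin{theorem}\label{T4}
If $E\in\mathcal F^n$ and $|E|=\omega_n$, then $\alpha(E)^2\le\Theta(E)\le Cn\,\delta(E)$.
\end{theorem}

In Theorems \ref{T1}, \ref{T2} and \ref{T4}, neither the exponent nor the dependence on $n$ can be improved, even for smooth convex bodies arbitrarily close to the ball (Proposition \ref{sharp}). We do not obtain numerical values for the absolute constants.

For convex bodies we also replace B\"or\"oczky's exponent $1680n$ by $(n+1)/2$ when $n\ge4$. The example following \cite[Corollary 5]{Bor} shows that this is optimal. Let $\delta_{BM}$ denote the logarithm of the Banach--Mazur distance.

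\begin{corollary}\label{C1}
Let $K$ be a convex body with $|K|^{n-1}|\Pi^*K|\ge(1-\varepsilon)(\omega_n/\omega_{n-1})^n$, where $0<\varepsilon\le\frac12$. Then $\delta_{BM}(K,B^n)\le C_n\,\zeta_n(\varepsilon)$, where $C_n$ depends only on $n$ and
\[
\zeta_2(\varepsilon)=\varepsilon^{1/2},\qquad \zeta_3(\varepsilon)=(\varepsilon\log(1/\varepsilon))^{1/2},\qquad \zeta_n(\varepsilon)=\varepsilon^{2/(n+1)}\quad(n\ge4).
\]
\end{corollary}

Section \ref{S2} lists the known results that we use. Section \ref{S3} proves Theorem \ref{T4} for large $n$ in an $L^1$ neighborhood of the ball whose size does not depend on $n$. Section \ref{S4} shows that the Busemann--Petty centroid inequality survives the removal of an ellipsoidal summand of fixed size. The main theorems are proved in Section \ref{S5}, and Section \ref{S6} contains two questions.

Several ideas come from earlier work. The use of centroid bodies to write an affine energy as an anisotropic one is taken from Haddad, Jim\'enez and Montenegro \cite{HJM} and Nguyen \cite{Nguyen}. From the work of Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} on the $L_2$ Sobolev inequality we take two devices. One is to cut a perturbation by height and apply the sharp inequality to its top part. The other, used earlier by Christ \cite{Christ}, is to pass from local to global estimates along a continuous rearrangement. The decomposition \eqref{split} of the deficit is from \cite{FJ}. A calibration was used for the quantitative isoperimetric inequality by Hensel and Laux \cite{HL}.

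\section{Preliminaries}\label{S2}

We write $B^n$ for the unit ball and $\sigma$ for the rotation invariant probability measure on $S^{n-1}$. For functions on the sphere, $\nabla$ and $\Delta$ are the spherical gradient and Laplacian, and norms refer to $\sigma$.

\subsection{Convex bodies}

Our reference is \cite{Sch}. The support and radial functions of an origin-symmetric convex body $K$ are $h_K$ and $\rho_K$. Its volume radius is
\[
\vr(K)=(|K|/\omega_n)^{1/n}=\|\rho_K\|_n\ge\|\rho_K\|_1 .
\]
The Brunn--Minkowski inequality says that $\vr(K+L)\ge\vr(K)+\vr(L)$. Borell's lemma \cite[Appendix III]{MiS} gives
\begin{equation}\label{borell}
\Big(\frac1{|K|}\int_K|x\cdot v|^8dx\Big)^{1/8}\le\frac C{|K|}\int_K|x\cdot v|\,dx,\qquad v\in\R^n .
\end{equation}
By a theorem of Ball \cite{Ball}, if $\varphi$ is an even log-concave function on $\R^2$ with finite positive integral, then $\xi\mapsto(\int_0^\infty s^2\varphi(s\xi)\,ds)^{1/3}$ is the radial function of an origin-symmetric convex body.

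\subsection{Functions of bounded variation and sets of finite perimeter}

Our reference is \cite{Maggi}. The perimeter of $E$ is denoted by $P(E)$. For an origin-symmetric convex body $K$ and $f\in BV(\R^n)$, the anisotropic Sobolev inequality (see \cite{FiMP2}) reads
\begin{equation}\label{wulff}
\int_{\R^n}h_K(\nu^f)\,d|Df|\ge n\omega_n^{1/n}\vr(K)\,\|f\|_{n'} .
\end{equation}

By the divergence theorem, the second term in \eqref{Theta} equals
\[
\frac1{n\omega_n}\Big(P(E)-\int_E\frac{n-1}{|x-x_0|}\,dx\Big).
\]
Hence
\begin{equation}\label{trivial}
\alpha(E)^2\le\Theta(E)\le5+\delta(E).
\end{equation}
The integral over $E$ is continuous under $L^1$ convergence, uniformly in $x_0$. Thus $\Theta$, like $\alpha$ and $\delta$, is continuous when sets converge in $L^1$ together with their perimeters. Every $E\in\mathcal F^n$ is such a limit of bounded open polyhedral sets of the same volume.

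We need two Euclidean stability theorems with constants $C_n$ depending on $n$. Fusco and Julin \cite{FJ} proved that
\begin{equation}\label{fj}
\Theta(E)\le C_n\,\delta(E).
\end{equation}
Fuglede \cite{Fug} proved that if a convex body $K$ has volume $\omega_n$, centroid $0$, and $\delta(K)$ small enough in terms of $n$, then
\begin{equation}\label{fug}
(1-d)B^n\subset K\subset(1+d)B^n\quad\text{for some }d\le C_n\,\zeta_n(\delta(K)).
\end{equation}

\subsection{Steiner symmetrization and polarization}\label{SS3}

Let $M$ be an origin-symmetric convex body and $u\in S^{n-1}$. For $t\in[0,2]$, translate each chord of $M$ parallel to $u$ along its line, so that the signed height of its midpoint over $u^\perp$ is multiplied by $1-t$. The resulting origin-symmetric convex bodies $M_t$ have volume $|M|$ and depend continuously on $t$. The body $M_1$ is the Steiner symmetral of $M$, and $M_2$ is a reflection of $M$. Finitely many Steiner symmetrizations bring $M$ arbitrarily close to a centered ball.

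Let $H$ be a half-space, and let $E'$ be the reflection of $E\in\mathcal F^n$ in $\partial H$. The polarization of $E$ is
\[
E^H=((E\cup E')\cap H)\cup((E\cap E')\setminus H).
\]
It satisfies $|E^H|=|E|$ and $P(E^H)\le P(E)$. The latter follows by mollification from the invariance of $\|\nabla f\|_1$ under polarization \cite{BS}. Finitely many polarizations bring $E$ arbitrarily close in $L^1$ to a ball \cite{VS}. If $E$ is bounded, then translating $H$ until it contains $E$ joins $E^H$ to $E$ by an $L^1$-continuous path of polarizations of $E$.

\subsection{Spherical harmonics}

See \cite{Gro}. We write $g_k$ for the component of degree $k$ of $g\in L^2(\sigma)$, so that $-\Delta g_k=k(k+n-2)g_k$. Put
\[
\kappa_n=\int|u_1|\,d\sigma=\frac{2\omega_{n-1}}{n\omega_n},\qquad\text{so that}\quad\sqrt{2/\pi}\le\sqrt n\,\kappa_n\le1 .
\]
The cosine transform $\mathsf Cg(v)=\kappa_n^{-1}\int|u\cdot v|g(u)\,d\sigma(u)$ multiplies $g_k$ by $\lambda_k$, where $\lambda_k=0$ for odd $k$ and
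\begin{equation}\label{mult}
\lambda_0=1,\qquad\lambda_{k+2}=-\frac{k-1}{k+n+1}\,\lambda_k .
\end{equation}
For $n\ge3$ and bounded $g$, the reverse Poincar\'e inequality \cite[Theorem 4.7.2]{BGL} gives $|\nabla e^{t\Delta}g|^2\le(n-2)(e^{2(n-2)t}-1)^{-1}\|g\|_\infty^2$. Therefore
\begin{equation}\label{heat}
\int_0^\infty\|\nabla e^{t\Delta}g\|_\infty\,dt\le\frac{\pi\|g\|_\infty}{2\sqrt{n-2}} .
\end{equation}

\section{The isoperimetric deficit near the ball}\label{S3}

\begin{theorem}\label{local}
There are absolute constants $n_0$ and $\alpha_0>0$ such that $\Theta(E)\le Cn\,\delta(E)$ whenever $n\ge n_0$, $E\in\mathcal F^n$, $|E|=\omega_n$ and $\alpha(E)<\alpha_0$.
\end{theorem}

The proof rests on Lemmas \ref{centre}--\ref{outer}. By approximation we may assume that $E$ is bounded, open and polyhedral. In this section $n_0$ is large and $\alpha_0$ is small. The symbol $o(1)$ denotes a quantity that tends to $0$ as $n_0\to\infty$ and $\alpha_0\to0$, uniformly in $n\ge n_0$ and in $E$.

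Put $N=n-1$, and use the coordinates $y=|x|^N$ and $\theta=x/|x|$. For a function $p$ and a vector field $W$ orthogonal to $\theta$,
\begin{equation}\label{coord}
\frac{dx}{\omega_n}=\frac nN\,y^{1/N}dy\,d\sigma,\qquad
\operatorname{div}(p\theta+W)\frac{dx}{n\omega_n}=\Big(\partial_y(yp)+\frac1N\operatorname{div}_{S^{n-1}}W\Big)dy\,d\sigma .
\end{equation}
Let $\chi(y,\theta)$ and $\chi_0(y)$ be the characteristic functions of $E$ and $B^n$, and let $m(y)=\int\chi(y,\theta)\,d\sigma$. Let $\mu$ be the restriction of $\mathcal H^{n-1}/(n\omega_n)$ to $\partial E$. For the intervals $I_1=(0,\frac19)$, $I_2=(\frac19,4)$ and $I_3=(4,\infty)$, define the nonnegative numbers
\[
\beta_i=\int_{\{y\in I_i\}}(1-\nu\cdot\theta)\,d\mu,\qquad
\gamma_i=\int_{I_i}(m-\chi_0)(y^{1/N}-1)\,dy .
\]
Let $\beta=\sum\beta_i$ and $\gamma=\sum\gamma_i$. The condition $|E|=\omega_n$ reads
\begin{equation}\label{vol}
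\int_0^\infty(m-\chi_0)\,y^{1/N}dy=0,
\end{equation}
so $\gamma=1-\int m\,dy$. The divergence theorem for the field $\theta$ gives $\int\nu\cdot\theta\,d\mu=\int m\,dy$. Hence
\begin{equation}\label{split}
\delta(E)=\beta-\gamma .
\end{equation}
Finally, set
\[
g(\theta)=\int_{I_2}(\chi-\chi_0)\,y^{-1/2}dy,\qquad\bar g=\int g\,d\sigma,\qquad G=\int g^2d\sigma,
\]
\[
a=\frac{|E\triangle B^n|}{\omega_n},\qquad V=\int_4^\infty y^{1/N}m\,dy,\qquad R=G+V+\beta .
\]
Then $|g|\le2$, $\|g\|_1\le Ca$, $\gamma_3\le V\le a$, and $\Theta(E)\le a^2+\beta$.

\begin{lemma}\label{centre}
After a translation of $E$, we have $\int g(\theta)\,\theta\,d\sigma=0$ and $a\le C\sqrt{\alpha_0}$.
\end{lemma}

\begin{proof}
Let $U$ be the radial Lipschitz function equal to $5$, $2y^{-1/2}-1$ and $0$ for $y$ in $I_1$, $I_2$ and $I_3$, respectively. The function $x_0\mapsto\int_EU(x-x_0)\,dx$ is $C^1$ and has compact support. Translate $E$ so that its maximum is attained at $0$. The Euclidean gradient of $U$ is $-Ny^{-1/2-1/N}\theta$ for $y\in I_2$ and vanishes elsewhere. Its integral over $E$ is zero, and by \eqref{coord} this means that $\int g\,\theta\,d\sigma=0$.

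Choose $x_1$ with $|E\triangle(x_1+B^n)|<\alpha_0\omega_n$. Since $U\ge1$ on $B^n$ and $U\le1$ outside,
\[
\int_{E\triangle B^n}|U-1|\,dx=\int_{B^n}U\,dx-\int_EU\,dx\le\int_{B^n}U\,dx-\int_EU(x-x_1)\,dx\le5\alpha_0\omega_n .
\]
For $0<s<\frac12$, the shell $|y-1|<s$ has volume at most $Cs\,\omega_n$, and $|U-1|\ge cs$ outside it. Thus $a\le C(s+\alpha_0/s)$. Take $s=\sqrt{\alpha_0}$.
\end{proof}

We keep this position of $E$ for the rest of the section.

\begin{lemma}\label{rays}
We have
\begin{equation}\label{gam}
N(\gamma_1+\gamma_2)\le\tfrac34G+\tfrac N2\beta_1+C\beta_2,
\end{equation}
\begin{equation}\label{aux}
\bar g^2\le o(1)R,\qquad\sup_{y>4}m(y)\le CR,\qquad a^2\le CR .
\end{equation}
\end{lemma}

\begin{proof}
Almost every open ray from the origin meets $\partial E$ transversally in finitely many points, none of which has $y\in\{\frac19,4\}$. Let $T_i(\theta)$ be the sum of the values $y\in I_i$ at which the ray with direction $\theta$ enters $E$. The radial projection from $\partial E$ to $S^{n-1}$ has Jacobian $|\nu\cdot\theta|/y$, and $1-\nu\cdot\theta\ge2(\nu\cdot\theta)_-$. The area formula therefore gives
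\begin{equation}\label{entry}
\int T_i\,d\sigma=\int_{\{y\in I_i\}}(\nu\cdot\theta)_-\,d\mu\le\beta_i/2 .
\end{equation}
In particular, $S=\{T_2>0\}$ satisfies $\sigma(S)\le\frac92\beta_2$. For $\theta\notin S$ there is $u\in[\frac13,2]$ such that, on $I_2$, $\chi(\cdot,\theta)$ is the characteristic function of $\{y<u^2\}$. Then $g(\theta)=2(u-1)$. Put
\[
\Gamma(\theta)=N\int_0^4(\chi-\chi_0)(y^{1/N}-1)\,dy,\qquad v(\theta)=\int_0^4(\chi-\chi_0)\,y^{1/N}dy .
\]
Note that $N|y^{1/N}-1|\le4^{1/N}|\log y|$ on $(0,4)$. There are three cases.

If $\theta\in S$, then $\Gamma\le C$ and $|v-g|\le C$.

If $\theta\notin S$ and $u=\frac13$, then $g^2=\frac{16}9$. Thus $\Gamma\le\int_0^1|\log y|\,dy=1\le\frac34g^2$ and $|v-g|\le Cg^2$.

If $\theta\notin S$ and $u>\frac13$, then every $y\in I_1$ with $\chi(y,\theta)=0$ is followed by an entry point in $I_1$. The set of such $y$ thus has measure at most $T_1$. Since $|s\log s|\le\frac75|s-1|$ on $(0,2]$, for large $N$ we get
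\[
\Gamma\le NT_1+4^{1/N}\int_1^u4s\log s\,ds\le NT_1+4^{1/N}\tfrac7{10}g^2\le NT_1+\tfrac34g^2,
\]
\[
|v-g|\le T_1+\Big|\int_1^{u^2}(y^{1/N}-y^{-1/2})\,dy\Big|\le T_1+Cg^2 .
\]

Integrating the bounds for $\Gamma$ and using \eqref{entry} gives \eqref{gam}. By \eqref{vol}, $\int v\,d\sigma=-V$, so the bounds for $v-g$ give $|\bar g|\le CR$. Since also $|\bar g|\le Ca=o(1)$, the first estimate in \eqref{aux} follows.

If $y>4$ and $\chi(y,\theta)=1$, then $\theta\in S$, or $g(\theta)=2$, or $T_3(\theta)\ge4$. Hence $m(y)\le\sigma(S)+G/4+\beta_3/8\le CR$. Finally,
\[
a=2|E\setminus B^n|/\omega_n\le C(\|g\|_1+\sigma(S)+V),
\]
and $\sigma(S),V\le1$, so $a^2\le CR$.
\end{proof}

\begin{lemma}\label{calib}
We have $N\beta_2\ge\frac9{10}(G-\bar g^2)$.
\end{lemma}

\begin{proof}
For $s>0$ let $w=\frac95\int_s^\infty e^{t\Delta}(g-\bar g)\,dt$. This function is smooth, and $-\Delta w=\frac95e^{s\Delta}(g-\bar g)$. By \eqref{heat}, $|\nabla w|\le\frac15$ for large $n$. By Lemma \ref{centre}, $w$ contains only harmonics of degree at least $2$, whose eigenvalues are at least $2n$. Therefore
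\begin{equation}\label{gap}
\|\nabla w\|_2^2\le\frac{\|\Delta w\|_2^2}{2n}\le\frac{81}{50N}(G-\bar g^2).
\end{equation}
On the shell $\frac19\le y\le4$ put $W=-y^{-1/2}\nabla w$ and $p=\frac59|W|^2$. Since $|W|^2\le\frac9{25}$, we have $(1-p)^2+|W|^2\le1$. Consequently $1-\nu\cdot\theta\ge\nu\cdot(W-p\theta)$.

The function $yp=\frac59|\nabla w|^2$ does not depend on $y$. The divergence theorem on $E\cap\{y\in I_2\}$, with \eqref{coord} and $\int\Delta w\,d\sigma=0$, gives
\begin{align*}
\beta_2&\ge-\frac1N\int g\,\Delta w\,d\sigma+\frac59\int|\nabla w|^2\big(\chi(4,\theta)-\chi(\tfrac19,\theta)\big)\,d\sigma\\
&\ge-\frac1N\int g\,\Delta w\,d\sigma-\frac59\|\nabla w\|_2^2 .
\end{align*}
Insert \eqref{gap} and let $s\to0$. This yields $N\beta_2\ge(\frac95-\frac9{10})(G-\bar g^2)$.
\end{proof}

\begin{lemma}\label{outer}
We have $N(\beta_3-\gamma_3)\ge V-o(1)R$.
\end{lemma}

\begin{proof}
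For $y>4$ put $z=1-2y^{-1/2}\in(0,1)$, so that $yz^2=(\sqrt y-2)^2$ and $\partial_y(yz^2)=z$. The map $\Phi:(y,\theta)\mapsto(yz^2,\theta)$ is a diffeomorphism from $\{y>4\}$ onto $\R^n\setminus\{0\}$. It stretches the directions orthogonal to $\theta$ by $z^{2/N}$ and the radial direction by $z^{2/N-1}$. So its Jacobian is $z^{1+2/N}$. With $t=\nu\cdot\theta$, its tangential Jacobian on $\partial E$ is
\[
\sqrt{z^4t^2+z^2(1-t^2)}\le(1-t)+z^2t .
\]
Indeed, the right side is positive, and its square exceeds that of the left side by $(1-z^2)(1-t)^2$.

Let $F=\Phi(E\cap\{y>4\})$. Then $\partial F\subset\{0\}\cup\Phi(\partial E\cap\{y>4\})$. The area formula and the divergence theorem for the field $z^2\theta$, which vanishes at $y=4$, give
\[
\frac{P(F)}{n\omega_n}\le\beta_3+\int_4^\infty z\,m\,dy .
\]
By Lemma \ref{centre}, $|F|/\omega_n\le a\le e^{-L}$, where $L$ depends only on $\alpha_0$ and $L\to\infty$ as $\alpha_0\to0$. The isoperimetric inequality and \eqref{coord} give
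\[
\frac{P(F)}{n\omega_n}\ge\Big(\frac{|F|}{\omega_n}\Big)^{1-1/n}\ge\Big(1+\frac Ln\Big)\frac{|F|}{\omega_n}\ge\Big(1+\frac LN\Big)\int_4^\infty z^{1+2/N}y^{1/N}m\,dy .
\]
Since $y^{-1/2}=(1-z)/2$, these two bounds imply
\[
\beta_3-\gamma_3\ge\int_4^\infty\Big[\Big(1+\frac LN\Big)z^{1+2/N}+2\Big(\frac{1-z}2\Big)^{1+2/N}-1\Big]y^{1/N}m\,dy .
\]
For $0<s<1$ we have $s^{1+2/N}\ge s+\frac2Ns\log s\ge s-\frac1N$. Also $z^{1+2/N}\ge z^2$. Hence the bracket is at least $(Lz^2-3)/N$. Now $Lz^2-3\ge1$ outside an interval $4<y<4+o(1)$, so
\[
N(\beta_3-\gamma_3)\ge V-o(1)\sup_{y>4}m(y).
\]
The lemma follows from \eqref{aux}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $R'=G+V+\beta_1+\beta_2$. Lemma \ref{calib} and \eqref{aux} give $\frac89N\beta_2\ge\frac45G-o(1)R$. Together with \eqref{split}, \eqref{gam} and Lemma \ref{outer}, this gives, for large $N$,
\[
N\delta(E)\ge\frac N2\beta_1+\Big(\frac N9-C\Big)\beta_2+\frac G{20}+V-o(1)R\ge\frac{R'}{20}-o(1)R .
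\]
By \eqref{gam} and $\gamma_3\le V$ we have $\gamma\le R'$. Hence, by \eqref{split},
\[
R\le\delta(E)+2R'\le(1+40N)\delta(E)+o(1)R .
\]
Fix $n_0$ and $\alpha_0$ so that the last term is at most $R/2$. Then $\Theta(E)\le a^2+\beta\le CR\le Cn\,\delta(E)$.
\end{proof}

\section{Definition and properties of centroid bodies}\label{S4}

Let $\mathcal M^n$ be the class of origin-symmetric convex bodies of volume $\omega_n$. The centroid body of $M\in\mathcal M^n$, normalized so that $\Gamma B^n=B^n$, is defined by
\[
h_{\Gamma M}(v)=\mathsf C(\rho_M^{n+1})(v)=\frac{n+1}{n\kappa_n\omega_n}\int_M|x\cdot v|\,dx .
\]
Thus $\Gamma(AM)=A\Gamma M$ for $A\in SL(n)$. Campi and Gronchi \cite{CG} proved that $|\Gamma M_t|$ is convex in $t$ for the bodies $M_t$ of Section \ref{SS3}. Since $|\Gamma M_2|=|\Gamma M|$, it follows that
\begin{equation}\label{cg}
|\Gamma M_t|\le|\Gamma M|,\qquad0\le t\le1 .
\end{equation}
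We prove the following strengthening of the Busemann--Petty inequality $\vr(\Gamma M)\ge1$.

\begin{theorem}\label{BP}
For every $M\in\mathcal M^n$ there are $A\in SL(n)$, a number $\tau\ge c$ and an origin-symmetric convex body $K$ such that
\[
\tau AB^n+K\subset\Gamma M\qquad\text{and}\qquad\tau+\vr(K)\ge1 .
\]
\end{theorem}

The first two lemmas produce a summand and estimate the volume of what remains.

\begin{lemma}\label{summand}
For each $\Lambda\ge1$ there is $r(\Lambda)>0$, independent of $n$ and tending to $1$ as $\Lambda\to1$, with the following property. If $M\in\mathcal M^n$, $h$ is a positive multiple of $h_{\Gamma M}$, and $\Lambda^{-1}\le h\le\Lambda$ on $S^{n-1}$, then $h-r(\Lambda)|\cdot|$ is convex on $\R^n$.
\end{lemma}

\begin{proof}
It suffices to prove convexity on each two-dimensional subspace, which we identify with $\R^2$. The marginal of $\chi_M$ on this subspace is even and log-concave. By polar coordinates and Ball's theorem, there is an origin-symmetric convex body $L\subset\R^2$ with
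\begin{equation}\label{planar}
h(v)=\frac14\int_{S^1}|\xi\cdot v|\,\rho_L(\xi)^3\,d\mathcal H^1(\xi)=\frac34\int_L|x\cdot v|\,dx,\qquad v\in\R^2 .
\end{equation}
For $L=B^2$ this expression equals $|v|$. Hence $h-r|\cdot|$ is convex on $\R^2$ whenever $r\le\min\rho_L^3$.

Let $\mathcal L_\Lambda$ be the family of all origin-symmetric planar convex bodies for which \eqref{planar} lies between $\Lambda^{-1}$ and $\Lambda$ on $S^1$. For $L\in\mathcal L_\Lambda$, John's theorem gives an ellipse $D$ with $D\subset L\subset\sqrt2D$. If its semiaxes are $a_1,a_2$, then \eqref{planar} in their directions gives $2^{-3/2}\Lambda^{-1}\le a_1a_2a_i\le\Lambda$ for $i=1,2$. So $a_1,a_2$ are bounded above and away from zero, and $\mathcal L_\Lambda$ is compact. Define $r(\Lambda)$ as the minimum of $\min\rho_L^3$ over $\mathcal L_\Lambda$.

By \eqref{mult}, the cosine transform is injective on even functions. Hence the compact families $\mathcal L_\Lambda$ decrease to $\{B^2\}$ as $\Lambda\downarrow1$, and $r(\Lambda)\to1$.
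\end{proof}

\begin{lemma}\label{inner}
Let $h$ be an even support function with $\int h\,d\sigma=1$ and $h\le\Lambda$ on $S^{n-1}$, and suppose that $h-r|\cdot|$ is convex. For $0\le t<r$, the body $K_t$ with support function $h-t|\cdot|$ satisfies
\[
t+\vr(K_t)\ge1-\frac{\Lambda-t}{(r-t)^2}\|\nabla h\|_2^2 .
\]
\end{lemma}

\begin{proof}
Write $K_t=Z+sB^n$, where $s=r-t$ and $h_Z=h-r|\cdot|\ge0$. Let $h$ be differentiable at $u\in S^{n-1}$, and put $w=|\nabla h(u)|$. The point $h_Z(u)u+\nabla h(u)$ lies in $Z$, so $K_t$ contains the ball of radius $s$ about it. If $w\le s$, it follows that
\[
\rho_{K_t}(u)\ge h_Z(u)+\sqrt{s^2-w^2}\ge(h(u)-t)(1-w^2/s^2).
\]
If $w>s$, the last expression is negative and so is again a lower bound. Integrate and use $\vr(K_t)\ge\|\rho_{K_t}\|_1$.
\end{proof}

To estimate $\|\nabla h\|_2$ we use the nonnegative quadratic form
\[
Q(g)=n\sum_{k\ge4}k(k+n-2)\lambda_k^2\|g_k\|_2^2,\qquad g\in L^2(\sigma).
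\]

\begin{lemma}\label{form}
For every $g\in L^2(\sigma)$,
\[
Q(g)\le\frac4{25}\|g\|_2^2\qquad\text{and}\qquad Q(g)\le n^2\iint|g(u)||g(v)|(u\cdot v)^4\,d\sigma(u)\,d\sigma(v).
\]
\end{lemma}

\begin{proof}
By \eqref{mult}, $k(k+n-2)\lambda_k^2$ decreases along even $k\ge4$. The coefficient of $\|g_4\|_2^2$ in $Q$ is $4n(n+2)(n+1)^{-2}(n+3)^{-2}\le\frac4{25}$. This proves the first bound.

For unit vectors $u,v$ with $u\cdot v=t$, integration in the plane containing them gives
\begin{gather*}
\int\sgn(u\cdot w)\sgn(v\cdot w)\,d\sigma(w)=\frac2\pi\arcsin t,\\
\int|u\cdot w||v\cdot w|\,d\sigma(w)=\frac2{\pi n}\big(\sqrt{1-t^2}+t\arcsin t\big).
\end{gather*}
The spherical gradient of $w\mapsto|u\cdot w|$ is $\sgn(u\cdot w)(u-(u\cdot w)w)$. Therefore
\[
n\|\nabla\mathsf Cg\|_2^2=\iint g(u)g(v)\,q(u\cdot v)\,d\sigma\,d\sigma,\qquad
q(t)=\frac2{\pi\kappa_n^2}\big((n-1)t\arcsin t-\sqrt{1-t^2}\big).
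\]
Let $\tilde q$ be $q$ minus its Taylor polynomial of degree $2$ at $0$. The Taylor coefficients of $\tilde q$ are nonnegative and summable. Hence the kernel $\tilde q(u\cdot v)$ is positive semidefinite, and $0\le\tilde q(t)\le\tilde q(1)t^4$. Moreover,
\[
\tilde q(1)\le n\big((n-1)(\tfrac\pi2-1)+\tfrac12\big)\le n^2 .
\]
The kernels $q$ and $\tilde q$ have the same multipliers in all degrees $k\ge3$, and the remaining multipliers of $\tilde q$ are nonnegative. Thus $Q(g)\le\iint g(u)g(v)\tilde q(u\cdot v)\,d\sigma\,d\sigma$, and the second bound follows.
\end{proof}

For $M\in\mathcal M^n$ put
\[
J(M)=\int\rho_M^{n+1}d\sigma=\frac{n+1}{n\omega_n}\int_M|x|\,dx\ge1,\qquad
\eta(M)=n\Big(\min_{A\in SL(n)}J(AM)-1\Big).
\]
The minimum exists because $J(AM)\to\infty$ as $\|A\|\to\infty$. The function $\eta$ is $SL(n)$ invariant and vanishes at $B^n$. It is continuous, since $M\subset\lambda M'$ implies $J(AM)\le\lambda^{n+1}J(AM')$ for every $A$. We call $M$ \emph{minimal} if the minimum is attained at the identity.

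\begin{lemma}\label{minimal}
Let $M\in\mathcal M^n$ be minimal, and put $J=J(M)$, $\eta=\eta(M)$ and $h=h_{\Gamma M}/J$. Then $\int h\,d\sigma=1$, and
\begin{equation}\label{rough}
cJ^{-4/3}\le h\le C\ \text{ on }S^{n-1},\qquad n\|\nabla h\|_2^2\le CJ^4 .
\end{equation}
If $\eta$ is below a suitable positive absolute constant, then also
\begin{equation}\label{fine}
\|h-1\|_\infty\le C\eta^{1/4},\qquad n\|\nabla h\|_2^2\le\tfrac35\eta .
\end{equation}
\end{lemma}

\begin{proof}
The function $\psi=\rho_M^{n+1}/J$ is an even probability density, and $h=\mathsf C\psi$. Differentiating $J(e^{tS}M)$ at $t=0$ gives $\int(u\cdot Su)\psi\,d\sigma=0$ for every traceless symmetric $S$. So $\psi_2=0$. Consequently, for unit vectors $v$,
\begin{equation}\label{iso}
\int(u\cdot v)^2\psi\,d\sigma=\frac1n,\qquad n\|\nabla h\|_2^2=Q(\psi).
\end{equation}
In particular $\kappa_nh(v)\le n^{-1/2}$, so $h\le C$ and $\omega_n^{-1}\int_M|x\cdot v|\,dx\le Jn^{-1/2}$. Since $\psi\le1+\rho_M^{n+8}$, inequality \eqref{borell} gives
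\begin{equation}\label{eighth}
\int(u\cdot v)^8\psi\,d\sigma\le\frac{105}{n^4}+\frac{n+8}{n\omega_n}\int_M(x\cdot v)^8dx\le\frac{CJ^8}{n^4}.
\end{equation}
H\"older's inequality now gives $\frac1n\le(\kappa_nh(v))^{6/7}(CJ^8n^{-4})^{1/7}$, which is the lower bound for $h$. Lemma \ref{form}, the Cauchy--Schwarz inequality and \eqref{eighth} give $Q(\psi)\le CJ^4$. This proves \eqref{rough}.

Now let $\eta\le1$, so that $J\le\frac32$. The convex function $\Psi(s)=ns+1-(n+1)s^{n/(n+1)}$ satisfies $\Psi(1)=\Psi'(1)=0$ and
\[
\int\Psi(\psi)\,d\sigma=(n+1)\big(1-J^{-n/(n+1)}\big)\le n(J-1)=\eta .
\]
For $0<s\le\frac{11}{10}$ we have $\Psi''(s)\ge\frac23(\frac{11}{10})^{-4/3}\ge\frac47$, so $\Psi(s)\ge\frac27(s-1)^2$. By convexity, $\Psi(s)\ge(s-1)/35$ for $s\ge\frac{11}{10}$. Write $\psi-1=a+b$, where $b=(\psi-1)\chi_{\{\psi>11/10\}}$. Then
\[
\|a\|_2^2\le\tfrac72\eta,\qquad\|b\|_1\le35\eta,\qquad0\le b\le\psi .
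\]
By the Cauchy--Schwarz inequality and \eqref{iso},
\[
|h(v)-1|\le\kappa_n^{-1}\|\psi-1\|_1^{1/2}(2/n)^{1/2}\le C\eta^{1/4}.
\]
In the same way, \eqref{eighth} gives $\int b(u)(u\cdot v)^4d\sigma(u)\le Cn^{-2}\|b\|_1^{1/2}$. By Lemma \ref{form}, $Q(b)\le C\eta^{3/2}$ and $Q(a)\le\frac{14}{25}\eta$. Since $\sqrt Q$ is a seminorm that vanishes on constants, $Q(\psi)\le\frac35\eta$ for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BP}]
The statement is invariant under $SL(n)$. We first treat the case where $J_*=\min_AJ(AM)$ is large. Put $M$ in isotropic position, so that $\omega_n^{-1}\int_M(x\cdot v)^2dx=\ell^2$ for all unit $v$. Then $J_*\le\frac{n+1}n\sqrt n\,\ell$, and \eqref{borell} gives $h_{\Gamma M}\ge c\sqrt n\,\ell$ on $S^{n-1}$. So there is an absolute constant $J_0$ such that $J_*>J_0$ implies $B^n\subset\Gamma M$. In that case take $\tau=\frac12$ and $K=\frac12B^n$.

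For minimal $M$, take $J,\eta,h$ as in Lemma \ref{minimal}. Suppose that $\Lambda^{-1}\le h\le\Lambda$, let $r=r(\Lambda)$, and let $K_t$ be as in Lemma \ref{inner}. For $0\le t<r$,
\begin{equation}\label{phi}
\Gamma M=JtB^n+JK_t,\qquad
\phi(t):=J\big(t+\vr(K_t)\big)-1\ge\frac\eta n-J\frac{\Lambda-t}{(r-t)^2}\|\nabla h\|_2^2 .
\end{equation}
By the Brunn--Minkowski inequality, $\phi$ is concave and $\phi(t)\le\phi(0)=\vr(\Gamma M)-1$. It suffices to find $t\ge c$ with $\phi(t)\ge0$ when $J\le J_0$.

As $\eta\to0$, \eqref{fine} and Lemma \ref{summand} allow us to take $\Lambda$ and $r$ tending to $1$, uniformly in $n$. Also $J\to1$. For $t=\frac1{10}$ the factor $J(\Lambda-t)/(r-t)^2$ then tends to $\frac{10}9<\frac54$. By \eqref{fine} and \eqref{phi}, there is therefore an absolute $\eta_0>0$ such that
\begin{equation}\label{small}
\vr(\Gamma M)-1\ge\phi(\tfrac1{10})\ge\frac\eta{4n}\qquad\text{if }\eta\le\eta_0 .
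\end{equation}
This settles the case $\eta\le\eta_0$.

Finally, suppose that $\eta>\eta_0$ and $J\le J_0$. By Section \ref{SS3} and \eqref{cg}, there is a continuous path in $\mathcal M^n$ from $M$ to a body with $\eta<\eta_0$, along which all centroid bodies have volume at most $|\Gamma M|$. Some body on this path has $\eta=\eta_0$. Applying \eqref{small} to a minimal linear image of that body gives
\[
\phi(0)=\vr(\Gamma M)-1\ge\frac{\eta_0}{4n}.
\]
By \eqref{rough}, $\Lambda$ and $r$ can be taken to be absolute constants, and \eqref{phi} gives $\phi(r/2)\ge-C_1/n$ with $C_1$ absolute. By concavity, $\phi(t)\ge0$ for $t=\frac r2\cdot\frac{\eta_0}{\eta_0+4C_1}$.
\end{proof}

\section{Proof of the main theorems}\label{S5}

\begin{proof}[Proof of Theorem \ref{T3}]
A nonzero function in $L^{n'}$ is not constant along any direction, so $h_{\Pi f}>0$ on $S^{n-1}$. Let $\lambda=(\omega_n/|\Pi^*f|)^{1/n}$ and $M=\lambda\Pi^*f\in\mathcal M^n$. Since $\rho_Mh_{\Pi f}=\lambda$, Fubini's theorem gives
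\begin{equation}\label{energy}
\int h_{\Gamma M}(\nu^f)\,d|Df|=\frac2{\kappa_n}\int\rho_M^{n+1}h_{\Pi f}\,d\sigma=\frac{2\lambda}{\kappa_n}=n\omega_n^{1/n}\|f\|_{n'}\big(1+\delta_a(f)\big).
\end{equation}
Take $A,\tau,K$ from Theorem \ref{BP}. Then $h_{\Gamma M}(v)\ge\tau|A^tv|+h_K(v)$, and $\int|A^t\nu^f|\,d|Df|=|D(f\circ A)|(\R^n)$. By \eqref{energy} and \eqref{wulff},
\[
1+\delta_a(f)\ge\tau\big(1+\delta(f\circ A)\big)+\vr(K)\ge1+c\,\delta(f\circ A).
\]

The other inequality is classical. Jensen's inequality gives $\lambda\le\int h_{\Pi f}\,d\sigma=\frac12\kappa_n|Df|(\R^n)$, so $\delta_a(f)\le\delta(f)$. Moreover, $\delta_a$ is $SL(n)$ invariant because $\Pi^*(f\circ A)=A^{-1}\Pi^*f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
The finitely many dimensions $n<n_0$ are covered by \eqref{fj}. Let $n\ge n_0$. By approximation and Theorem \ref{local}, we may assume that $E$ is bounded and $\alpha(E)\ge\alpha_0$.

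By Section \ref{SS3}, there is an $L^1$-continuous path of sets of volume $\omega_n$ and perimeter at most $P(E)$ from $E$ to a set of asymmetry less than $\alpha_0/2$. Some set $F$ on this path has $\alpha(F)=\alpha_0/2$. Theorem \ref{local} gives
\[
\alpha_0^2/4\le\Theta(F)\le Cn\,\delta(F)\le Cn\,\delta(E).
\]
Thus $n\delta(E)\ge c$, and the conclusion follows from \eqref{trivial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume that $|E|=\omega_n$. Let $A$ be given by Theorem \ref{T3} for $f=\chi_E$. By Theorem \ref{T4},
\[
\alpha_a(E)^2\le\alpha(A^{-1}E)^2\le Cn\,\delta(A^{-1}E)\le Cn\,\delta_a(E).
\]
Since $\alpha_a(E)\le2$, it follows that
\[
\frac{|E|^{n-1}|\Pi^*E|}{(\omega_n/\omega_{n-1})^n}=(1+\delta_a(E))^{-n}\le\frac1{1+n\delta_a(E)}\le1-c\,\alpha_a(E)^2 .\qedhere
\]
\end{proof}

The Euclidean case of Theorem \ref{T2}, with a constant depending on $n$, is in \cite{FuMP0,FiMP2}. To keep the linear dependence we select one level set by a refined H\"older inequality, in the spirit of \cite{Ald}.

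\begin{proof}[Proof of Theorem \ref{T2}]
By Theorem \ref{T3} and the affine invariance of $d_a$, it suffices to show that $d_a(f)^2\le Cn\,\delta(f)$. Assume that $\|f\|_{n'}=1$, and put $F=|f|^{n'}$. Let $E_t=\{f>t\}$ for $t>0$ and $E_t=\{f<t\}$ for $t<0$. We consider only those $t$ with $|E_t|>0$, and put
\[
u_t=\chi_{E_t}/|E_t|,\qquad H_t=\int(\sqrt{u_t}-\sqrt F)^2dx .
\]
The arithmetic--geometric mean inequality gives $u_t^{1/n'}F^{1/n}\le(1-\frac2n)u_t+\frac2n\sqrt{u_tF}$. Hence
\[
1=\int dt\int_{E_t}F^{1/n}dx\le\int|E_t|^{1/n'}\Big(1-\frac{H_t}n\Big)dt .
\]
On the other hand, the coarea formula gives $1+\delta(f)=\int|E_t|^{1/n'}(1+\delta(E_t))\,dt$. Therefore
\[
\int|E_t|^{1/n'}dt\ge1,\qquad\int|E_t|^{1/n'}\big(n\delta(E_t)+H_t\big)\,dt\le n\delta(f).
\]
So $n\delta(E_t)+H_t\le n\delta(f)$ for some $t$. Replacing $f$ by $-f$ if necessary, assume that $t>0$. As $f>0$ on $E_t$,
\[
\|F\sgn f-u_t\|_1=\|F-u_t\|_1\le2\sqrt{H_t}\le2\sqrt{n\delta(f)} .
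\]
By Theorem \ref{T4} there is a ball $D$ with $|D|=|E_t|$ and $\|u_t-\chi_D/|D|\|_1\le C\sqrt{n\delta(f)}$. Let $g=|D|^{-1/n'}\chi_D$, so that $\|g\|_{n'}=1$. Since $1<n'\le2$, we have $|f-g|^{n'}\le2|F\sgn f-g^{n'}|$ pointwise. Thus $\|f-g\|_{n'}^{n'}\le C\sqrt{n\delta(f)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The hypothesis gives $\delta_a(K)\le C\varepsilon$. By Theorem \ref{T3}, some affine image of $K$ has Euclidean deficit at most $C\varepsilon$. If $\varepsilon$ is small in terms of $n$, apply \eqref{fug}. Otherwise use John's bound $\delta_{BM}(K,B^n)\le\log n$.
\end{proof}

It remains to show that the estimates are optimal.

\begin{proposition}\label{sharp}
For every $n\ge2$ there are smooth convex bodies $K_\varepsilon$ of volume $\omega_n$, converging to $B^n$ as $\varepsilon\to0$, such that $\alpha_a(K_\varepsilon)>0$ and $n\,\delta(K_\varepsilon)\le C\alpha_a(K_\varepsilon)^2$.
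\end{proposition}

\begin{proof}
Write $u_1+iu_2=se^{i\vartheta}$, and let $Y(u)=s^3\cos3\vartheta$, a spherical harmonic of degree $3$. The moments $\int s^2d\sigma=2/n$ and $\int s^6d\sigma\le48/n^3$ show that $\|Y\|_2\le C\|Y\|_1$. Define $K_\varepsilon$ by its radial function $\rho=(1+\varepsilon Y)^{1/n}$. For small $\varepsilon>0$ this is a smooth convex body of volume $\omega_n$. In the rest of the proof the $O$ terms may depend on $n$. Since $\int\rho^{n-1}d\sigma\le1$,
\[
\delta(K_\varepsilon)=\int\rho^{n-1}\sqrt{1+|\nabla\log\rho|^2}\,d\sigma-1\le\frac{3(n+1)}{2n^2}\varepsilon^2\|Y\|_2^2+O(\varepsilon^3).
\]

To compute $\alpha_a(K_\varepsilon)$ it suffices to consider ellipsoids $D$ with $|D\triangle B^n|=O(\varepsilon)$. Such an ellipsoid is $x+e^SB^n$, with $S$ traceless and symmetric and with $x,S$ small. Then
\[
\rho_D^n=1+p+O(|x|^2+|S|^2),\qquad p(u)=n(x\cdot u+u\cdot Su),
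\]
and $\|\rho_D^n-1\|_1=O(\varepsilon)$ forces $|x|+|S|=O(\varepsilon)$. The frequencies of $\sgn Y$ in $\vartheta$ are odd multiples of $3$, so $\sgn Y$ is orthogonal to $p$. Hence
\[
\frac{|K_\varepsilon\triangle D|}{\omega_n}\ge\int(\varepsilon Y-p)\sgn Y\,d\sigma-O(\varepsilon^2)=\varepsilon\|Y\|_1-O(\varepsilon^2).
\]
The claim follows for all sufficiently small $\varepsilon$.
\end{proof}

For every $E\in\mathcal F^n$ we have $1-(1+\delta_a(E))^{-n}\le n\delta_a(E)\le n\delta(E)$ and $\alpha_a(E)\le\alpha(E)$. Dilating a competing ellipsoid to volume $|E|$ shows that also $\alpha_a(E)\le4d_a(\chi_E)$. So on the bodies $K_\varepsilon$ the estimates of Theorems \ref{T1}, \ref{T2} and \ref{T4} can all be reversed up to absolute factors.

\section{Open problems}\label{S6}

\begin{problem}
What is the largest constant $c$ for which Theorem \ref{T3} holds?
\end{problem}

Our proof loses most in the last case of Theorem \ref{BP}, where the constant depends on the size $\eta_0$ of the perturbative range.

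\begin{problem}
Does Theorem \ref{BP} have an analogue for $L_p$ centroid bodies and $L_p$ addition, with a constant depending only on $p$?
\end{problem}

A positive answer would compare the affine and Euclidean $L_p$ Sobolev deficits uniformly in the dimension, as Theorem \ref{T3} does for $p=1$.

\end{document}
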